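\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\inner}[2]{\langle {#1}, {#2} \rangle}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\numberwithin{equation}{section}

\begin{document}

\title{First-Order Theories of Close $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the first-order theory of a $C^*$-algebra changes under small perturbations in the Kadison--Kastler metric. We show that arbitrarily close separable $C^*$-algebras need not be elementarily equivalent, and that a single $\forall\exists$-sentence can tell them apart. We then construct a Lipschitz path of separable unital exact $C^*$-algebras no two of which have isomorphic ultrapowers, even after tensoring with the Jiang--Su algebra or with $\cl O_\infty$. In the other direction, we prove that the universal theory is constant along every path of unital $C^*$-algebras which is H\"older continuous with exponent greater than $1/2$. Thus two blocks of quantifiers can detect a Lipschitz deformation, while one block never does.
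\end{abstract}
\maketitle

\section{Introduction}

Kadison and Kastler \cite{KK72} measured the distance $d(\cl A,\cl B)$ between two $C^*$-algebras on a Hilbert space by the Hausdorff distance between their unit balls, and conjectured that sufficiently close algebras are unitarily conjugate. This is true for separable nuclear $C^*$-algebras on a separable Hilbert space \cite{CSSWW12}, and it has recently been proved for all von Neumann algebras \cite{OAI26a}. On the other hand, Choi and Christensen \cite{CC83} found arbitrarily close non-separable $C^*$-algebras which are not isomorphic. Arbitrarily close separable $C^*$-algebras which are not unitarily conjugate are constructed in \cite{OAI26b}, where no assertion is made about abstract isomorphism.

Even when no isomorphism is available, close $C^*$-algebras have a great deal in common. For instance, if their matrix amplifications are uniformly close, then they have the same $K$-theory and the same Cuntz semigroup (see \cite{CSSW10,PTWW14}). The model theory of $C^*$-algebras \cite{FHL21} is a general source of such results, because the value of every first-order sentence is uniformly continuous for $d$. The modulus of continuity depends on the sentence, which leaves the following question. Is there an $\epsilon>0$ such that $d(\cl A,\cl B)<\epsilon$ forces $\cl A$ and $\cl B$ to be elementarily equivalent? Equivalently, does the isomorphism form of the Kadison--Kastler conjecture become true after passing to ultrapowers?

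We show that the answer is no. In fact, there is a family $(\cl A_t)$ of separable unital exact $C^*$-algebras, indexed by an interval, such that
\[ d(M_m(\cl A_s),M_m(\cl A_t))\leq 52|s-t|\quad\text{for all }m, \]
and no ultrapower of $\cl A_s$ is isomorphic to an ultrapower of $\cl A_t$ when $s\neq t$. The algebras can be chosen to absorb the Jiang--Su algebra $\cl Z$ or the Cuntz algebra $\cl O_\infty$.

We also determine how many quantifiers are needed to see such a deformation. One $\forall\exists$-sentence, which asks for an almost central copy of $M_2$, is already non-constant along a Lipschitz path. No universal sentence has this property: along an arbitrary Lipschitz path, each algebra embeds into an ultrapower of every other one.

The closest earlier work is \cite{OAI26b}, and our examples are variants of the algebras considered there. Three of our ingredients appear in that paper: algebras of sequences with a prescribed limit, the representations of Pytlik and Szwarc \cite{PS86} tensored with the left regular representation, and the use of the right regular representation as a test. The uniform continuity of these representations is also discussed in \cite{BOT13}. The obstruction in \cite{OAI26b} is an identity between tensor norms which involves the spatial commutant. We work instead with parameters for which there is an isolated eigenvalue, and we place several representations side by side. The multiplicity of the eigenvalue then restricts the sizes of almost central matrix algebras, and this restriction survives in ultrapowers.

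In section 2, we construct the algebras and prove the restriction just mentioned.

In section 3, we treat the case of two representations. We obtain close algebras, which may be taken to be primitive, with different $\forall\exists$-theories and different central sequence algebras.

In section 4, we use matrices of all prime sizes to recover the parameter $t$ from the theory of $\cl A_t$.

In section 5, we show that a perturbation of size $\gamma$ gives, on finite-dimensional subspaces, maps which are multiplicative up to an error of order $\gamma^2$. The result on universal theories follows. This section uses the main theorem of \cite{OAI26a}; the other sections do not.

Our references for tensor products and exactness, and for continuous logic, are \cite{BO08} and \cite{BBHU08,FHL21}. All tensor products of $C^*$-algebras are minimal, and $\cl A^{\cl U}$ denotes a norm ultrapower. We close the introduction by collecting the definitions and standard facts that we need.

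\begin{defn}\cite{KK72}
For $C^*$-algebras $\cl A,\cl B\subseteq B(\cl H)$, the \textbf{Kadison--Kastler distance} $d(\cl A,\cl B)$ is the Hausdorff distance, in the operator norm, between their closed unit balls.
\end{defn}

\begin{defn}\cite{FHL21}
A quantifier-free formula is a continuous real function of the norms of finitely many $*$-polynomials. A \textbf{sentence} is obtained from such formulas by applying continuous functions and suprema and infima over the unit ball, until no variable is free. A sentence is \textbf{universal} if it has the form $\sup_x f(x)$, and is a \textbf{$\forall\exists$-sentence} if it has the form $\sup_x\inf_y f(x,y)$, where $x,y$ are tuples and $f$ is quantifier-free. Two $C^*$-algebras are \textbf{elementarily equivalent} if every sentence has the same value in both.
\end{defn}

\begin{prop}\cite{BBHU08}\label{los}
Every sentence has the same value in $\cl A$ and in $\cl A^{\cl U}$. Two $C^*$-algebras are elementarily equivalent if and only if they have isomorphic ultrapowers.
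\end{prop}

\begin{prop}\cite{LOR97}\label{lift}
Every $*$-homomorphism $M_k\to\cl A^{\cl U}$ is induced by a family of $*$-homomorphisms $M_k\to\cl A$.
\end{prop}

Throughout, $F$ is the free group on $a,b$, with identity $e$ and word length $|\cdot|$, and $S=\{a,a^{-1},b,b^{-1}\}$. We write $\lambda$ and $\rho$ for the left and right regular representations on $\cl K=\ell^2(F)$, and we set $\cl C=C^*(\lambda(F))$. A unitary representation of $F$ is \textbf{tempered} if it is weakly contained in $\lambda$.

\begin{prop}\cite{BHV08,DIX77,KES59}\label{tempered}
The following representations of $F$ are tempered:
\begin{enumerate}
\item the tensor product of a tempered representation with any unitary representation;
\item a permutation representation all of whose stabilizers are amenable;
\item a representation $\pi$ having a total set of vectors $\xi$ for which $\inner{\pi(\cdot)\xi}{\xi}\in\ell^2(F)$.
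\end{enumerate}
Every tempered representation $\pi$ satisfies $\|\sum_{g\in S}\pi(g)\|\leq2\sqrt3$.
\end{prop}

Centralizers of non-trivial elements of $F$ are cyclic. Hence (2) applies to the action of $F$ by conjugation on $F\setminus\{e\}$, and by simultaneous conjugation on $(F\times F)\setminus\{(e,e)\}$.

\section{A Lipschitz Family of Embeddings of $C^*_r(F)$}

We fix the interval $I=[\frac57,\frac34]$ and the function $\beta(r)=3r+r^{-1}$. Since $\beta'\geq\frac{26}{25}$ on $I$ and $\beta(\frac57)=\frac{124}{35}$, for all $r,s,t\in I$ we have
\begin{equation}\label{gaps}
|\beta(s)-\beta(t)|\geq|s-t|,\qquad \beta(r)-2\sqrt3>\tfrac1{28}\geq|s-t|.
\end{equation}

Let $r\in I$ and write $r=\sin\theta$ with $0<\theta<\pi/2$. For $g\in S$, let $R(g)$ be the unitary on $\cl K$ which fixes $\delta_x$ for $x\neq e,g$ and satisfies
\[ R(g)\delta_e=\cos\theta\,\delta_e-r\delta_g,\qquad R(g)\delta_g=r\delta_e+\cos\theta\,\delta_g .\]
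Then $\lambda(g)R(g^{-1})\lambda(g)^*=R(g)^*$. So there is a unitary representation $\pi_r$ of $F$ with
\[ \pi_r(g)=R(g)\lambda(g)\quad\text{for all }g\in S,\]
and $\pi_r(h)-\lambda(h)$ has finite rank for every $h\in F$. These are the representations of \cite{PS86} with a real parameter. The next two lemmas record known properties of them, and we include proofs in order to have explicit constants.

\begin{lemma}\label{PS}
For $s,t\in I$, we have $\sup_{h\in F}\|\pi_s(h)-\pi_t(h)\|\leq13|s-t|$, and $\pi_s\otimes\overline{\pi_t}$ is tempered.
\end{lemma}
\begin{proof}
Let $h=g_1\cdots g_n$ be a reduced word. The vectors $e_j=\delta_{g_1\cdots g_j}$, $0\leq j\leq n$, are orthonormal. Define $J_j$ by $J_je_j=e_{j-1}$, $J_je_{j-1}=-e_j$, and $J_j=0$ on the orthogonal complement of these two vectors. Moving the translations to the right gives
\[ \pi_r(h)=U_n\lambda(h),\quad\text{where } U_j=\exp(\theta J_1)\cdots\exp(\theta J_j),\quad U_0=1 .\]
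Put $\eta_j=U_je_j$. Since $U_{j-1}e_j=e_j$, we have
\begin{equation}\label{eta}
\eta_0=e_0,\qquad \eta_j=r\eta_{j-1}+\cos\theta\,e_j .
\end{equation}
Moreover,
\[ \frac{dU_n}{d\theta}U_n^*=\sum_{j=1}^nU_{j-1}J_jU_{j-1}^*=T-T^*, \]
where $Te_j=\eta_{j-1}$ for $1\leq j\leq n$ and $T$ vanishes on the other basis vectors. By \eqref{eta}, $\inner{Te_j}{e_i}$ is zero for $i\geq j$ and has modulus at most $r^{j-1-i}$ for $i<j$. Summing over the diagonals, $\|T\|\leq(1-r)^{-1}\leq4$. As $d\theta/dr\leq4/\sqrt7$ on $I$, the derivative of $r\mapsto\pi_r(h)$ has norm at most $32/\sqrt7<13$.

Next, $\pi_r(h)\delta_e=\eta_n$. Thus \eqref{eta} shows that $\delta_e$ is cyclic and that $\inner{\pi_r(h)\delta_e}{\delta_e}=r^{|h|}$. The vectors $\pi_s(x)\delta_e\otimes\overline{\pi_t(y)\delta_e}$, $x,y\in F$, are therefore total, and the corresponding coefficients are
\[ h\mapsto s^{|x^{-1}hx|}\,t^{|y^{-1}hy|}\leq s^{-2|x|}t^{-2|y|}(st)^{|h|}.\]
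They are square summable, because $3(st)^2\leq\frac{243}{256}<1$. Now apply Proposition \ref{tempered}.
\end{proof}

\begin{lemma}\label{eigenvalue}
Let $r\in I$ and $Y_r=\sum_{g\in S}\pi_r(g)$. The part of the spectrum of $Y_r$ in $(2\sqrt3,\infty)$ consists of the eigenvalue $\beta(r)$, which has multiplicity one.
\end{lemma}
\begin{proof}
For $x\neq e$, call the three words $gx$ with $g\in S$ and $|gx|=|x|+1$ the children of $x$. Then
\[ Y_r\delta_e=4r\delta_e+\cos\theta\sum_{x\in S}\delta_x,\qquad
Y_r\delta_x=\cos\theta\,\delta_e-r\delta_{x^{-1}}+\sum_{y\text{ child of }x}\delta_y\quad(x\in S),\]
and $Y_r\delta_x=\sum_{g\in S}\delta_{gx}$ for $|x|\geq2$. Substitution shows that the function
\[ f(e)=\frac{4r}{\cos\theta},\qquad f(x)=(3r)^{1-|x|}\quad(x\neq e)\]
satisfies $Y_rf=\beta(r)f$. It belongs to $\cl K$ since $3r^2>1$.

Now let $\xi\in\cl K$ with $\xi(e)=0$. Whenever $y$ is a child of $x$, we use the inequality $2|\xi(x)\xi(y)|\leq\frac1{\sqrt3}|\xi(x)|^2+\sqrt3|\xi(y)|^2$. This gives
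\[ \inner{Y_r\xi}{\xi}\leq(\sqrt3+r)\sum_{|x|=1}|\xi(x)|^2+2\sqrt3\sum_{|x|\geq2}|\xi(x)|^2\leq2\sqrt3\|\xi\|^2 .\]
Since this holds on a subspace of codimension one, the spectral projection of $Y_r$ for $(2\sqrt3,\infty)$ has rank at most one.
\end{proof}

Let $\bb K$ be the algebra of compact operators on $\cl K$, and set
\[ \cl Q=\cl C\otimes(\cl C+\bb K)\subseteq B(\cl K\otimes\cl K).\]
The unitary $W_r$ defined by $W_r(\delta_h\otimes\xi)=\delta_h\otimes\pi_r(h)\xi$ conjugates $\lambda(g)\otimes1$ to $\lambda(g)\otimes\pi_r(g)$; this is Fell's absorption principle. So we have unital embeddings
\[ \tau_r:\cl C\to\cl Q,\qquad \tau_r(c)=W_r(c\otimes1)W_r^*,\qquad \tau_r(\lambda(g))=\lambda(g)\otimes\pi_r(g).\]
Lemma \ref{PS} gives $\|W_s-W_t\|\leq13|s-t|$. Hence, for every $C^*$-algebra $\cl D$,
\begin{equation}\label{lipschitz}
\|(\tau_s\otimes\id)(c)-(\tau_t\otimes\id)(c)\|\leq26|s-t|\,\|c\|,\qquad c\in\cl C\otimes\cl D.
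\end{equation}

For $\br=(r_1,\dots,r_j)\in I^j$, let $\tau_\br=\tau_{r_1}\oplus\cdots\oplus\tau_{r_j}:\cl C\to M_j(\cl Q)$. Let $\tilde\rho(g)$ be the direct sum of $j$ copies of $\rho(g)\otimes1$. These unitaries commute with $M_j(\cl Q)$, and we consider the self-adjoint operator
\[ X_\br=\sum_{g\in S}\tilde\rho(g)\,\tau_\br(\lambda(g)).\]

\begin{prop}\label{spectrum}
The part of the spectrum of $X_\br$ in $(2\sqrt3,\infty)$ consists of the eigenvalues $\beta(r_1),\dots,\beta(r_j)$, counted with multiplicity.
\end{prop}
\begin{proof}
The $i$-th summand of $X_\br$ is $\sum_{g\in S}\rho(g)\lambda(g)\otimes\pi_{r_i}(g)$. On the reducing subspace $\delta_e\otimes\cl K$ it equals $Y_{r_i}$. On the orthogonal complement it has norm at most $2\sqrt3$, by Proposition \ref{tempered}.
\end{proof}

The operator $X_\br$ is built with the help of the commutant of $M_j(\cl Q)$. The next lemma turns its spectrum into information about the algebra itself.

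\begin{lemma}\label{divisibility}
Let $\br\in I^j$ and $\delta>0$. Let $J$ be a compact interval, possibly a point, such that the spectral projection of $X_\br$ for $J$ has finite rank $m\geq1$ and the rest of the spectrum has distance at least $\delta$ from $J$. Suppose that $\cl D$ is a unital $C^*$-algebra and $\psi:M_k\to M_j(\cl Q)\otimes\cl D$ is a unital $*$-homomorphism with
\[ \epsilon:=\max_{g\in\{a,b\}}\ \max_{w\in U(k)}\big\|[\psi(w),\tau_\br(\lambda(g))\otimes1]\big\|<\frac\delta8 .\]
Then $M_k$ embeds unitally into $M_m(\cl D)$.
\end{lemma}
\begin{proof}
We work in the $C^*$-algebra $\cl E=B((\cl K\otimes\cl K)^j)\otimes\cl D$. Let $X=X_\br\otimes1$ and let $P$ be its spectral projection for $J$, so that $P\cl EP\cong M_m(\cl D)$. Fix $w\in U(k)$, and put $X'=\psi(w)X\psi(w)^*$ and $P'=\psi(w)P\psi(w)^*$. The commutator bound also holds for $g=a^{-1},b^{-1}$, and $\psi(w)$ commutes with $\tilde\rho(g)\otimes1$. Hence $\|X'-X\|\leq4\epsilon$.

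We estimate $P'-P$ by the argument of Davis and Kahan \cite{DK70}. After subtracting the same scalar from $X$ and $X'$, we may assume that $J=[-c,c]$. The element $Z=(1-P')P$ satisfies
\[ X'Z-ZX=(1-P')(X'-X)P,\qquad \|X'Z\|\geq(c+\delta)\|Z\|,\qquad\|ZX\|\leq c\|Z\|.\]
So $\|Z\|\leq\eta:=4\epsilon/\delta<\frac12$. The same bound holds for $(1-P)P'$, and therefore $\|P'-P\|\leq\eta$.

The Haar average $\bar P=\int_{U(k)}\psi(w)P\psi(w)^*\,dw$ is a positive contraction which commutes with $\psi(M_k)$, and $\|\bar P-P\|\leq\eta$. Its spectrum lies in $[0,\eta]\cup[1-\eta,1]$. Its spectral projection $P''\in\cl E$ for $[1-\eta,1]$ commutes with $\psi(M_k)$ and satisfies $\|P''-P\|\leq2\eta<1$. Thus $P''$ and $P$ are unitarily equivalent in $\cl E$, and $x\mapsto\psi(x)P''$ is a unital embedding of $M_k$ into $P''\cl EP''\cong M_m(\cl D)$.
\end{proof}

\begin{defn}
Let $\br_n\in I^{k_n}$ for $n\in\bb N$. We define
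\[ \cl A((\br_n))=\big\{(\tau_{\br_n}(c)+y_n)_n:\ c\in\cl C,\ y_n\in M_{k_n}(\cl Q),\ \|y_n\|\to0\big\},\]
acting diagonally on the separable Hilbert space $\cl H=\bigoplus_n(\cl K\otimes\cl K)^{k_n}$.
\end{defn}

\begin{prop}\label{close}
The set $\cl A((\br_n))$ is a separable unital exact $C^*$-algebra. Suppose that $\br'_n\in I^{k_n}$ and that corresponding entries of $\br_n$ and $\br_n'$ differ by at most $\gamma$, for all $n$. Then for every concrete unital $C^*$-algebra $\cl D$,
\[ d\big(\cl A((\br_n))\otimes\cl D,\ \cl A((\br'_n))\otimes\cl D\big)\leq52\gamma .\]
\end{prop}
\begin{proof}
The set $\cl A((\br_n))$ is the sum of a copy of $\cl C$ and the ideal $\bigoplus_nM_{k_n}(\cl Q)$ of $\prod_nM_{k_n}(\cl Q)$. So it is a separable unital $C^*$-algebra, and a split extension of $\cl C$ by this ideal. It is exact because $\cl C$ is exact and exactness is preserved by split extensions, minimal tensor products and $c_0$-sums \cite{BO08}.

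Similarly, $\cl A((\br_n))\otimes\cl D$ consists of the sequences
\begin{equation}\label{elements}
x=\big((\tau_{\br_n}\otimes\id)(c)+y_n\big)_n,\qquad c\in\cl C\otimes\cl D,\quad y_n\in M_{k_n}(\cl Q)\otimes\cl D,\quad\|y_n\|\to0 .
\end{equation}
Here $\|c\|=\lim_n\|x_n\|\leq\|x\|$. If $\|x\|\leq1$, then replacing each $\br_n$ by $\br_n'$ gives an element $x'$ of the second algebra with $\|x-x'\|\leq26\gamma$, by \eqref{lipschitz}. The contraction $x'/\max\{1,\|x'\|\}$ is within $52\gamma$ of $x$. The argument is symmetric in the two algebras.
\end{proof}

\section{Central Sequences and the $\forall\exists$-Theory}

For $s,t\in I$, let $\cl B_{s,t}$ be the algebra obtained by taking $\br_n=(s,t)$ for all $n$. It consists of the convergent sequences in $M_2(\cl Q)$ whose limit lies in $\tau_{(s,t)}(\cl C)$. We write $u_g=\tau_{(s,t)}(\lambda(g))$, and we use the same symbol for the constant sequence. Consider the $\forall\exists$-sentence
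\[ \sigma=\sup_{x_1,x_2}\ \inf_v\ \max\big\{\|[v,x_1]\|,\ \|[v,x_2]\|,\ \|v^2\|,\ \|vv^*v-v\|,\ 1-\|v\|\big\},\]
where all variables range over the unit ball.

\begin{thm}\label{AE}
Let $s,t\in I$ be distinct. Then $d(\cl B_{s,s},\cl B_{s,t})\leq52|s-t|$, while
\[ \sigma(\cl B_{s,s})=0\qquad\text{and}\qquad\sigma(\cl B_{s,t})>0.\]
In particular, arbitrarily close separable $C^*$-algebras need not be elementarily equivalent.
\end{thm}

A nonzero partial isometry $v$ with $v^2=0$ generates a copy of $M_2$, which need not be unital. To apply Lemma \ref{divisibility}, we first show that almost central projections cannot be small.

Since $\cl C\cap\bb K=0$, there is a quotient map $M_2(\cl Q)\to M_2(\cl C\otimes\cl C)$. Its kernel is $M_2(\cl C\otimes\bb K)$, because the extension $0\to\bb K\to\cl C+\bb K\to\cl C\to0$ splits. Let $\tr$ denote the canonical faithful tracial state of $M_2(\cl C\otimes\cl C)$, and also its pullback to $M_2(\cl Q)$.

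\begin{lemma}\label{large}
If $p\in M_2(\cl Q)$ is a nonzero projection with $\|[p,u_g]\|\leq\frac15$ for $g=a,b$, then $\tr(p)>\frac13$.
\end{lemma}
\begin{proof}
For $g\in S$, let $p_g=u_gpu_g^*$. Then $\|(1-p_g)p\|\leq\frac15$, so $pp_gp\geq\frac{24}{25}p$. Therefore, for every trace $\operatorname{T}$ which is finite on $p$,
\begin{equation}\label{overlap}
\sum_{g\in S}\operatorname{T}(pp_gp)\geq\tfrac{96}{25}\operatorname{T}(p).
\end{equation}
Note that $\frac{96}{25}>2\sqrt3$.

Suppose first that $p$ belongs to $M_2(\cl C\otimes\bb K)=\cl C\otimes\bb K(\cl K^2)$. Let $\operatorname{T}$ be the canonical faithful semifinite trace on $\cl C''\,\bar\otimes\,B(\cl K^2)$. There is a finite rank projection $f$ with $\|p-(1\otimes f)p\|<1$. So $p$ is equivalent to a subprojection of $1\otimes f$, and $0<\operatorname{T}(p)<\infty$. Set $\pi=\pi_s\oplus\pi_t$. The representation $g\mapsto\Ad u_g$ on $L^2(\operatorname{T})$ is the tensor product of the conjugation representation on $\ell^2(F)$ with $\pi\otimes\overline\pi$. It is tempered by Lemma \ref{PS}. Hence the left side of \eqref{overlap} is at most $2\sqrt3\operatorname{T}(p)$, which is a contradiction.

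Thus the image $\dot p$ of $p$ in $M_2(\cl C\otimes\cl C)$ is nonzero, and $\tr(p)>0$. The image of $u_g$ is $1_2\otimes\lambda(g)\otimes\lambda(g)$. Conjugation by these unitaries on $L^2(\tr)$ fixes the scalar matrices, and is tempered on their orthogonal complement. Let $z\in M_2$ be the conditional expectation of $\dot p$ onto the scalar matrices, so that $z\geq0$ and $\tr(z)=\tr(p)$. By \eqref{overlap},
\[ \tfrac{96}{25}\tr(p)\leq4\tr(z^2)+2\sqrt3\big(\tr(p)-\tr(z^2)\big)\leq\big(2\sqrt3+(4-2\sqrt3)\|z\|\big)\tr(p).\]
It follows that $\|z\|>\frac23$, and hence $\tr(p)=\tr(z)\geq\frac12\|z\|>\frac13$.
\end{proof}

\begin{prop}\label{noflip}
Let $s\neq t$, and let $v\in\cl B_{s,t}$ be a partial isometry such that $v^2=0$ and $\|[v,u_g]\|\leq|s-t|/50$ for $g=a,b$. Then $v=0$.
\end{prop}
\begin{proof}
Suppose that $v\neq0$. Passing to a nonzero coordinate, we may assume that $v\in M_2(\cl Q)$. Put $\epsilon=|s-t|/50$. Since $u_g$ is unitary, $\|[v^*,u_g]\|\leq\epsilon$ as well. The projections $v^*v$, $vv^*$ and $1-v^*v-vv^*$ therefore commute with $u_a$ and $u_b$ up to $4\epsilon<\frac15$. By Lemma \ref{large}, the first two have trace greater than $\frac13$. The third then has trace less than $\frac13$, and so it is zero by the same lemma.

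Hence there is a unital $*$-homomorphism $\psi:M_2\to M_2(\cl Q)$ with matrix units $v^*v$, $v^*$, $v$, $vv^*$. For $w\in U(2)$ and $g=a,b$, we have
\[ \|[\psi(w),u_g]\|\leq6\epsilon<|s-t|/8 .\]
By Proposition \ref{spectrum} and \eqref{gaps}, Lemma \ref{divisibility} applies with $J=\{\beta(t)\}$, $m=1$, $\delta=|s-t|$ and $\cl D=\bb C$. It embeds $M_2$ into $\bb C$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AE}]
The distance estimate is Proposition \ref{close}. Let $v_n\in\cl B_{s,s}$ have the matrix unit $E_{21}\otimes1$ in the $n$-th coordinate and zero elsewhere. This matrix unit commutes with $\tau_{(s,s)}(\cl C)$. So $\|[v_n,x]\|\to0$ for every $x\in\cl B_{s,s}$, and $\sigma(\cl B_{s,s})=0$.

Suppose that $\sigma(\cl B_{s,t})=0$, and let $\omega$ be a free ultrafilter on $\bb N$. Taking $x_1=u_a$ and $x_2=u_b$, we obtain a nonzero partial isometry $v\in\cl B_{s,t}^\omega$ which has square zero and commutes with $u_a$ and $u_b$. By Proposition \ref{lift}, $v$ is represented by a sequence of partial isometries of square zero. By Proposition \ref{noflip}, these vanish on a set belonging to $\omega$. This is a contradiction.
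\end{proof}

The same proof gives the following.

\begin{cor}
Let $s\neq t$, and let $\omega$ be a free ultrafilter on $\bb N$. The central sequence algebra $\cl B_{s,s}'\cap\cl B_{s,s}^\omega$ contains a copy of $M_2$, while $\cl B_{s,t}'\cap\cl B_{s,t}^\omega$ does not.
\end{cor}

The algebras $\cl B_{s,t}$ have large centers, but this can be avoided.

\begin{cor}
Theorem \ref{AE} remains true for the primitive $C^*$-algebras $\cl B_{s,t}+\bb K(\cl H)$.
\end{cor}
\begin{proof}
The algebra $\cl B_{s,t}$ commutes with a multiple of $\rho(a)$, which has no eigenvectors, so it contains no nonzero compact operator. Hence $\|x\|\leq\|x+y\|$ for $x\in\cl B_{s,t}$ and $y\in\bb K(\cl H)$, and the proof of the distance estimate is unchanged. The partial isometries $v_n$ above tend to zero $*$-strongly, so they are asymptotically central in $\cl B_{s,s}+\bb K(\cl H)$.

It remains to extend Proposition \ref{noflip} to $v\in\cl B_{s,t}+\bb K(\cl H)$. Applying that proposition in the quotient by $\bb K(\cl H)$, we see that $v$ is compact. Then $p=v^*v$ has finite rank and satisfies \eqref{overlap} for the usual trace on $B(\cl H)$. But $g\mapsto u_g$ is a multiple of $\lambda$, so its action by conjugation on the Hilbert--Schmidt operators is tempered. Hence $p=0$.
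\end{proof}

\section{A Path of Pairwise Inequivalent $C^*$-Algebras}

For each prime $k$ choose $q_k\in I$, in such a way that these points are dense in $I$. Let $(k_n)$ be a sequence of primes in which every prime occurs infinitely often. For $t\in I$, we set
\[ \br_n(t)=(t,q_{k_n},\dots,q_{k_n})\in I^{k_n},\qquad\cl A_t=\cl A((\br_n(t))).\]
We will estimate each distance $|t-q_k|$ by means of the following invariant.

\begin{defn}
For a unital $C^*$-algebra $\cl A$, let $Z_k(\cl A)$ be the set of nonzero $*$-homomorphisms $\psi:M_k\to\cl A$ such that $\psi(1)$ is central. If this set is not empty, we define
\[ \varphi_k(\cl A)=\sup_{\|x_1\|,\|x_2\|\leq1}\ \inf_{\psi\in Z_k(\cl A)}\ \max_{l=1,2}\ \max_{w\in U(k)}\|[\psi(w),x_l]\| .\]
\end{defn}

\begin{lemma}\label{invariant}
If $Z_k(\cl A)\neq\emptyset$, then $\varphi_k(\cl A^{\cl U})=\varphi_k(\cl A)$ for every ultrafilter $\cl U$.
\end{lemma}
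\begin{proof}
Every family in $Z_k(\cl A)$ induces an element of $Z_k(\cl A^{\cl U})$. Conversely, lift $\psi\in Z_k(\cl A^{\cl U})$ to $*$-homomorphisms $\psi_i$ by Proposition \ref{lift}, and let $z_i=\psi_i(1)$. Then $z_i\neq0$ for $\cl U$-almost all $i$. If $z_i$ is not central, then there is $y_i\in z_i\cl A(1-z_i)$ of norm one, and $[z_i,y_i]=y_i$. Since $\psi(1)$ is central, this cannot happen for $\cl U$-almost all $i$. Thus $\psi$ is induced by a family in $Z_k(\cl A)$.

Write $f(x,\psi)$ for the double maximum in the definition, where $x=(x_1,x_2)$. By the compactness of $U(k)$, we have $f(x,\psi)=\lim_{\cl U}f(x^{(i)},\psi_i)$ for representing families $(x^{(i)})$ and $(\psi_i)$. Choosing almost optimal $\psi_i$ in each coordinate, we get
\[ \inf_{\psi\in Z_k(\cl A^{\cl U})}f(x,\psi)=\lim_{\cl U}\ \inf_{\psi\in Z_k(\cl A)}f(x^{(i)},\psi).\]
Contractions in $\cl A^{\cl U}$ are represented by families of contractions, so the lemma follows by taking the supremum over $x$.
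\end{proof}

\begin{prop}\label{estimate}
Let $\cl D$ be a simple unital $C^*$-algebra with $(K_0(\cl D),[1])\cong(\bb Z,1)$. For every $t\in I$ and every prime $k$,
\[ \tfrac18|t-q_k|\leq\varphi_k(\cl A_t\otimes\cl D)\leq52|t-q_k| .\]
\end{prop}
\begin{proof}
For each $n$ with $k_n=k$, let $\psi_n\in Z_k(\cl A_t\otimes\cl D)$ be the inclusion of the scalar matrices into the $n$-th coordinate. Let $x$ be a contraction, written as in \eqref{elements}. By \eqref{lipschitz}, its $n$-th coordinate is within $26|t-q_k|+\|y_n\|$ of $1_k\otimes(\tau_{q_k}\otimes\id)(c)$, which commutes with the scalar matrices. Hence
\[ \|[\psi_n(w),x]\|\leq52|t-q_k|+2\|y_n\|,\qquad w\in U(k).\]
Letting $n\to\infty$ through the indices with $k_n=k$ proves the upper bound.

For the lower bound, we may assume that $\delta=|t-q_k|$ is positive. Let
\[ x_1=\big(\tau_{\br_n(t)}(\lambda(a))\otimes1\big)_n,\qquad x_2=\big(\tau_{\br_n(t)}(\lambda(b))\otimes1\big)_n,\]
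and suppose that some $\psi\in Z_k(\cl A_t\otimes\cl D)$ satisfies $\max_l\max_w\|[\psi(w),x_l]\|<\delta/8$. Choose a coordinate $n$ at which $\psi(1)$ is nonzero, and put $j=k_n$.

The algebra $M_j(\cl Q)\otimes\cl D$ has trivial center. Indeed, $\cl Q''=\cl C''\,\bar\otimes\,B(\cl K)$ is a factor and $\cl D$ has a faithful irreducible representation, so $M_j(\cl Q)\otimes\cl D$ has a faithful factor representation. The $n$-th coordinate map is onto this algebra. Consequently the $n$-th coordinate of $\psi$ is unital.

By Proposition \ref{spectrum} and \eqref{gaps}, we can now apply Lemma \ref{divisibility} to $\br_n(t)$, with the above $\delta$. If $j\neq k$, we take $J=\beta(I)$, for which $m=j$. If $j=k$, we take $J=\{\beta(t)\}$, for which $m=1$. In both cases $M_k$ embeds unitally into $M_m(\cl D)$, so $m[1]$ is divisible by $k$ in $K_0(\cl D)$. But in neither case does $k$ divide $m$, which is a contradiction.
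\end{proof}

\begin{thm}\label{path}
Let $\cl D$ be $\bb C$, $\cl Z$ or $\cl O_\infty$. The $C^*$-algebras $\cl A_t\otimes\cl D$, $t\in I$, are separable, unital and exact, and
\[ d\big(M_m(\cl A_s\otimes\cl D),M_m(\cl A_t\otimes\cl D)\big)\leq52|s-t|\quad\text{for all }m .\]
If $s\neq t$, then no ultrapower of $\cl A_s\otimes\cl D$ is isomorphic to an ultrapower of $\cl A_t\otimes\cl D$. That is, no two of these algebras are elementarily equivalent.
\end{thm}
\begin{proof}
The first assertions follow from Proposition \ref{close}. Each of the three algebras $\cl D$ satisfies the hypothesis of Proposition \ref{estimate}. Given $s\neq t$, choose a prime $k$ with $q_k$ so close to $s$ that $52|s-q_k|<\frac18|t-q_k|$. Then $\varphi_k(\cl A_s\otimes\cl D)<\varphi_k(\cl A_t\otimes\cl D)$, and we conclude by Lemma \ref{invariant} and Proposition \ref{los}.
\end{proof}

Alekseev, Farah and Thom \cite{AFT26} showed, under forcing axioms, that a sequence of unital Elliott-classifiable $C^*$-algebras is determined by its reduced product, up to reordering and finitely many terms. For separable exact algebras, not even the theories of the terms are determined, and no additional axiom is needed to see this.

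\begin{cor}
There are separable unital exact $C^*$-algebras $\cl E_n$ and $\cl F_n$, $n\in\bb N$, such that
\[ \prod_n\cl E_n\Big/\bigoplus_n\cl E_n\cong\prod_n\cl F_n\Big/\bigoplus_n\cl F_n,\]
although no $\cl E_n$ is elementarily equivalent to any $\cl F_m$.
\end{cor}
\begin{proof}
Take $\cl E_n=\cl A_s$ and $\cl F_n=\cl A_{t_n}$, where $t_n\neq s$ and $t_n\to s$. Since $d(\cl E_n,\cl F_n)\to0$, the two reduced products coincide as subalgebras of $\prod_nB(\cl H)/\bigoplus_nB(\cl H)$.
\end{proof}

\section{A Stability Theorem for the Universal Theory}

We now show that the sentence in Theorem \ref{AE} cannot be replaced by a universal one, for our path or for any other Lipschitz path. In this section, all subalgebras of $B(\cl H)$ contain the identity operator. We need the following two results.

\begin{thm}\cite{OAI26a}\label{strongKK}
For every $\epsilon>0$ there is $\delta(\epsilon)>0$ with the following property. If $\cl M$ and $\cl N$ are von Neumann algebras on the same Hilbert space and $d(\cl M,\cl N)<\delta(\epsilon)$, then $\cl N=u\cl Mu^*$ for a unitary $u$ with $\|u-1\|<\epsilon$.
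\end{thm}

\begin{prop}\cite{KR67}\label{KR}
If $\alpha$ is a $*$-automorphism of a von Neumann algebra $\cl M$ and $\|\alpha-\id\|<2$, then $\alpha=\Ad v$ for a unitary $v\in\cl M$ with $\|v-1\|\leq\|\alpha-\id\|$.
\end{prop}

We set $\delta_0=\delta(10^{-3})$ and $\kappa=4/\delta_0$. Our argument requires a linear rate in Theorem \ref{strongKK}, which can be obtained by applying the theorem to a power of the conjugating unitary.

\begin{lemma}\label{linear}
Let $\cl M$ and $\cl N$ be von Neumann algebras with $\gamma=d(\cl M,\cl N)<\delta_0$. Then there is a $*$-isomorphism $\Theta:\cl M\to\cl N$ such that $\|\Theta(x)-x\|\leq\kappa\gamma\|x\|$ for all $x\in\cl M$.
\end{lemma}
\begin{proof}
We may assume that $\gamma>0$. Put $\epsilon=10^{-3}$. Recall that a unitary $u$ with $\|u-1\|<2$ equals $e^{ih}$ for some self-adjoint $h\in C^*(u)$ with $\|h\|\leq\frac\pi2\|u-1\|$. Let
\[ \eta=\inf\{\|h\|:h=h^*,\ e^{ih}\cl Me^{-ih}=\cl N\}.\]
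Theorem \ref{strongKK} gives $\eta<2\epsilon$. It suffices to prove that $\eta\leq\gamma/\delta_0$, for then we can take $\Theta=\Ad e^{ih}$ with $\|h\|\leq2\gamma/\delta_0$.

Suppose that $\eta>\gamma/\delta_0$. Choose $h$ as in the definition of $\eta$ with $\|h\|<\min\{2\eta,2\epsilon\}$, and an integer $k$ with $\frac1{40}\leq k\|h\|\leq\frac1{20}$. By the triangle inequality,
\[ d(\cl M,e^{ikh}\cl Me^{-ikh})\leq k\gamma\leq\frac{\gamma}{20\eta}<\delta_0 .\]
So there is a unitary $u$ with $\|u-1\|<\epsilon$ such that $w=u^*e^{ikh}$ normalizes $\cl M$. We have $\|w-1\|\leq0.051$. By Proposition \ref{KR}, $w=vv'$ for unitaries $v\in\cl M$ and $v'\in\cl M'$ with $\|v-1\|\leq0.102$ and $\|v'-1\|\leq0.153$. Taking logarithms, we get $w=e^{iz}$, where $z$ is the sum of a self-adjoint element of $\cl M$ and a self-adjoint element of $\cl M'$, and $\|z\|\leq\frac12$.

If $\|x\|,\|y\|\leq\frac12$, then the exponential series gives
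\[ \|e^{ix}-e^{iy}-i(x-y)\|\leq(e^{1/2}-1)\|x-y\|\leq\tfrac23\|x-y\| .\]
Hence $\|kh-z\|\leq3\|e^{ikh}-w\|\leq3\epsilon$. The unitary $e^{-iz/k}$ normalizes $\cl M$, so $u_1=e^{ih}e^{-iz/k}$ conjugates $\cl M$ onto $\cl N$. Moreover,
\[ \|u_1-1\|\leq\|h-z/k\|\leq3\epsilon/k\leq0.12\|h\| .\]
Thus $u_1=e^{ih_1}$ with $\|h_1\|\leq\frac15\|h\|<\eta$, contrary to the definition of $\eta$.
\end{proof}

For a finite-dimensional operator system $E$ in a $C^*$-algebra, let $E^{(2)}=\Span\{xy:x,y\in E\}$. This is a finite-dimensional operator system containing $E$.

\begin{lemma}\label{quadratic}
Let $\cl A,\cl B\subseteq B(\cl H)$ be $C^*$-algebras with $\gamma=d(\cl A,\cl B)<\delta_0$. Let $E\subseteq\cl A$ be a finite-dimensional operator system and let $\epsilon>0$. Then there is a unital self-adjoint linear map $\Phi:E^{(2)}\to\cl B$ such that
\begin{align*}
(1-\epsilon)\|x\|\leq\|\Phi(x)\|&\leq(1+\epsilon)\|x\|, && x\in E^{(2)},\\
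\|\Phi(xy)-\Phi(x)\Phi(y)\|&\leq(2\kappa^2\gamma^2+\epsilon)\|x\|\|y\|, && x,y\in E.
\end{align*}
\end{lemma}
\begin{proof}
Let $\cl G=C^*(\cl A,\cl B)$. In the universal representation of $\cl G$, the weak closures of $\cl A$ and $\cl B$ are $\cl A^{**}$ and $\cl B^{**}$. By Kaplansky's density theorem and the weak* compactness of balls, $d(\cl A^{**},\cl B^{**})\leq\gamma$. Let $\Theta:\cl A^{**}\to\cl B^{**}$ be given by Lemma \ref{linear}.

Let $\iota:E^{(2)}\to\cl G$ be the inclusion. For a linear map $\Phi:E^{(2)}\to\cl G^{**}$, define a bilinear map on $E\times E$ by
\[ L(\Phi)(x,y)=\Phi(xy)-x\Phi(y)-\Phi(x)y+xy .\]
Then $L$ is affine in $\Phi$, and
\begin{equation}\label{defect}
\Phi(xy)-\Phi(x)\Phi(y)=L(\Phi)(x,y)-(\Phi(x)-x)(\Phi(y)-y).
\end{equation}
In particular, the restriction of $\Theta$ to $E^{(2)}$ satisfies
\begin{equation}\label{three}
\|\Theta\|\leq1,\qquad\|\Theta-\iota\|\leq\kappa\gamma,\qquad\|L(\Theta)\|\leq\kappa^2\gamma^2 .
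\end{equation}
These conditions are convex, and we transfer them from $\cl B^{**}$ to $\cl B$ as in the principle of local reflexivity.

Choose a basis of $E^{(2)}$ which consists of self-adjoint elements and contains $1$. Approximating the images of the basis elements under $\Theta$, we obtain a net of unital self-adjoint linear maps $\Phi_i:E^{(2)}\to\cl B$ converging to $\Theta$ in the point-weak* topology. Fix $\nu>0$ and a finite $\nu$-net $x_1,\dots,x_p$ in the unit sphere of $E^{(2)}$. Since $\Theta$ is isometric, there are $f_l\in\cl G^*$ of norm one with $\operatorname{Re}f_l(\Theta(x_l))>1-\nu$. After passing to a tail of the net, every convex combination $\Phi$ of the $\Phi_i$ satisfies
\begin{equation}\label{lower}
\operatorname{Re}f_l(\Phi(x_l))>1-\nu,\qquad 1\leq l\leq p.
\end{equation}

Let $\hat\otimes$ denote the projective tensor product of normed spaces, and let
\[ Y=B(E^{(2)},\cl G)\oplus_\infty B(E^{(2)},\cl G)\oplus_\infty B(E\hat\otimes E,\cl G).\]
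Let $K\subseteq Y$ be the product of the closed balls of radii $1$, $\kappa\gamma$ and $\kappa^2\gamma^2$. For a finite-dimensional normed space $V$, we have $B(V,\cl G)^{**}=B(V,\cl G^{**})$ isometrically \cite{DEA73}. So the triples $(\Phi_i,\Phi_i-\iota,L(\Phi_i))\in Y$ converge weak* in $Y^{**}$ to $(\Theta,\Theta-\iota,L(\Theta))$. By \eqref{three} and Goldstine's theorem, this limit lies in the weak* closure of $K$. Thus no functional in $Y^*$ strictly separates $K$ from the convex hull of these triples. By the Hahn--Banach theorem, the two convex sets are at distance zero. Hence some convex combination $\Phi$ of the $\Phi_i$ satisfies
\[ \|\Phi\|\leq1+\nu,\qquad\|\Phi-\iota\|\leq\kappa\gamma+\nu,\qquad\|L(\Phi)\|\leq\kappa^2\gamma^2+\nu .\]
By \eqref{lower}, $\|\Phi(x)\|\geq1-\nu-\nu(1+\nu)$ whenever $\|x\|=1$. By \eqref{defect}, for contractions $x,y\in E$,
\[ \|\Phi(xy)-\Phi(x)\Phi(y)\|\leq\kappa^2\gamma^2+\nu+(\kappa\gamma+\nu)^2 .\]
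It remains to take $\nu$ small enough.
\end{proof}

Since the error is quadratic in $\gamma$, it disappears when a sufficiently regular path is cut into many short pieces.

\begin{thm}\label{universal}
Let $(\cl E_t)_{t\in[0,1]}$ be unital $C^*$-subalgebras of $B(\cl H)$ such that $d(\cl E_s,\cl E_t)\leq c|s-t|^\alpha$ for some $c>0$ and $\alpha>\frac12$. Then each $\cl E_s$ embeds unitally into an ultrapower of each $\cl E_t$. Consequently, the value of every universal sentence is constant along the path.
\end{thm}
\begin{proof}
After reparametrizing, it is enough to embed $\cl E_0$ into an ultrapower of $\cl E_1$. Fix a finite-dimensional operator system $E\subseteq\cl E_0$ and $0<\epsilon<1$. Choose $n$ so large that $\gamma=cn^{-\alpha}$ satisfies
\[ \gamma<\delta_0\qquad\text{and}\qquad2\kappa^2\gamma^2n=2\kappa^2c^2n^{1-2\alpha}<\epsilon .\]
Let $\nu>0$ and $E_0=E$. For $j=0,\dots,n-1$, we apply Lemma \ref{quadratic} with tolerance $\nu$ to $E_j\subseteq\cl E_{j/n}$. This gives a map $\Phi_j:E_j^{(2)}\to\cl E_{(j+1)/n}$, and we let $E_{j+1}$ be its range, which is again a finite-dimensional operator system.

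Let $\Psi_j=\Phi_{j-1}\cdots\Phi_0:E^{(2)}\to E_j$ for $1\leq j\leq n$, and let $d_j$ be the supremum of $\|\Psi_j(xy)-\Psi_j(x)\Psi_j(y)\|$ over contractions $x,y\in E$. Then $d_1\leq2\kappa^2\gamma^2+\nu$. For $1\leq j<n$, writing $x'=\Psi_j(x)$ and $y'=\Psi_j(y)$, we have
\[ \Psi_{j+1}(xy)-\Psi_{j+1}(x)\Psi_{j+1}(y)=\Phi_j\big(\Psi_j(xy)-x'y'\big)+\big(\Phi_j(x'y')-\Phi_j(x')\Phi_j(y')\big).\]
Therefore
\[ d_{j+1}\leq(1+\nu)d_j+(1+\nu)^{2j}(2\kappa^2\gamma^2+\nu).\]
If $\nu$ is small enough, then $d_n<\epsilon$, and the unital self-adjoint map $\Psi_{E,\epsilon}:=\Psi_n:E^{(2)}\to\cl E_1$ satisfies $(1-\epsilon)\|x\|\leq\|\Psi_{E,\epsilon}(x)\|\leq(1+\epsilon)\|x\|$.

Set $\Psi_{E,\epsilon}(x)=0$ for $x\in\cl E_0\setminus E^{(2)}$. Direct the pairs $(E,\epsilon)$ by increasing $E$ and decreasing $\epsilon$, and let $\cl U$ be an ultrafilter containing all tails. Then $x\mapsto(\Psi_{E,\epsilon}(x))_{E,\epsilon}$ is a unital isometric $*$-homomorphism from $\cl E_0$ into $\cl E_1^{\cl U}$.

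Finally, the value of a universal sentence in a unital subalgebra is at most its value in the whole algebra. So the last assertion follows from Proposition \ref{los}.
\end{proof}

\begin{remark}
Theorem \ref{universal} applies to the paths $t\mapsto\cl B_{s,t}$ and $t\mapsto\cl A_t\otimes\cl D$. Two questions are not settled by our arguments. We do not know whether sufficiently close $C^*$-algebras have the same universal theory when no path between them is given. Also, our examples are not simple, and we do not know whether sufficiently close simple $C^*$-algebras must be elementarily equivalent.
\end{remark}

\begin{thebibliography}{CSSWW12}

\bibitem[AFT26]{AFT26} V. Alekseev, I. Farah and A. Thom, \emph{Ulam stability for classes of nuclear $C^*$-algebras}, preprint (2026), arXiv:2606.03757.

\bibitem[BHV08]{BHV08} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

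\bibitem[BBHU08]{BBHU08} I. Ben Yaacov, A. Berenstein, C. W. Henson and A. Usvyatsov, \emph{Model theory for metric structures}, London Math. Soc. Lecture Note Ser. 350, Cambridge University Press, 2008, 315--427.

\bibitem[BO08]{BO08} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[BOT13]{BOT13} M. Burger, N. Ozawa and A. Thom, \emph{On Ulam stability}, Israel J. Math. 193 (2013), 109--129.

\bibitem[CC83]{CC83} M.-D. Choi and E. Christensen, \emph{Completely order isomorphic and close $C^*$-algebras need not be $*$-isomorphic}, Bull. London Math. Soc. 15 (1983), 604--610.

\bibitem[CSSW10]{CSSW10} E. Christensen, A. M. Sinclair, R. R. Smith and S. A. White, \emph{Perturbations of $C^*$-algebraic invariants}, Geom. Funct. Anal. 20 (2010), 368--397.

\bibitem[CSSWW12]{CSSWW12} E. Christensen, A. M. Sinclair, R. R. Smith, S. A. White and W. Winter, \emph{Perturbations of nuclear $C^*$-algebras}, Acta Math. 208 (2012), 93--150.

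\bibitem[DK70]{DK70} C. Davis and W. M. Kahan, \emph{The rotation of eigenvectors by a perturbation. III}, SIAM J. Numer. Anal. 7 (1970), 1--46.

\bibitem[Dea73]{DEA73} D. W. Dean, \emph{The equation $L(E,X^{**})=L(E,X)^{**}$ and the principle of local reflexivity}, Proc. Amer. Math. Soc. 40 (1973), 146--148.

\bibitem[Dix77]{DIX77} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

\bibitem[FHL+21]{FHL21} I. Farah, B. Hart, M. Lupini, L. Robert, A. Tikuisis, A. Vignati and W. Winter, \emph{Model theory of $C^*$-algebras}, Mem. Amer. Math. Soc. 271 (2021), no. 1324.

\bibitem[KK72]{KK72} R. V. Kadison and D. Kastler, \emph{Perturbations of von Neumann algebras. I. Stability of type}, Amer. J. Math. 94 (1972), 38--54.

\bibitem[KR67]{KR67} R. V. Kadison and J. R. Ringrose, \emph{Derivations and automorphisms of operator algebras}, Comm. Math. Phys. 4 (1967), 32--63.

\bibitem[Kes59]{KES59} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959), 336--354.

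\bibitem[Lor97]{LOR97} T. A. Loring, \emph{Lifting solutions to perturbing problems in $C^*$-algebras}, Fields Inst. Monogr. 8, Amer. Math. Soc., 1997.

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Universal strong Kadison--Kastler stability}, preprint (September 2026), \texttt{github.com/openai/math}.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{Close separable $C^*$-algebras without spatial conjugacy}, preprint (October 2026), \texttt{github.com/openai/math}.

\bibitem[PTWW14]{PTWW14} F. Perera, A. Toms, S. White and W. Winter, \emph{The Cuntz semigroup and stability of close $C^*$-algebras}, Anal. PDE 7 (2014), 929--952.

\bibitem[PS86]{PS86} T. Pytlik and R. Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. 157 (1986), 287--309.

\end{thebibliography}

\end{document}
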